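\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title[Supercritical families of lines]{Positive volume and strong slicing for \\ supercritical families of lines in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a measure on the lines of $\R^3$ that gives mass $O(|W|^{1+\eps})$ to the lines running the full length of any convex set $W$. When $\eps=0$, the Kakeya theorem of Wang and Zahl shows that the union of the lines has Hausdorff dimension $3$, while Besicovitch sets show that it may have volume zero. We prove that the union has positive volume whenever $\eps>0$. More precisely, the projections $\Pi_x(\bu,\bv)=\bu+x\bv$ from $\R^4$ to $\R^2$ send $\mu$ to an absolutely continuous measure for all $x$ outside a set of dimension less than $1$, and they obey a strong form of Marstrand's slicing theorem. In particular, every Borel set of dimension greater than $2$ in a nondegenerate $C^1$ line complex sweeps out positive volume.
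\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
One way to study the fibers of a family of maps $\Pi_x$ is to lift it to $\Psi_x=(\Pi_x,D_x\Pi_x)$. If the lift is bi-Lipschitz, then the dimension lost under $\Pi_x$ reappears, fiber by fiber, in the derivative. Orponen \cite{Or} introduced this device, and Bushling \cite{Bu} used it to prove a strong slicing theorem for transversal families. We apply it to the family behind the Kakeya problem:
\[
\Pi_x(\ell):=\bu+x\bv,\qquad \ell=(\bu,\bv)\in\R^2\times\R^2,\quad x\in\R.
\]
With one parameter and two-dimensional values, this family cannot be transversal. Its lift $\Psi_x(\ell)=(\bu+x\bv,\bv)$ is nevertheless a linear isomorphism.

We identify $\ell$ with the line $\ell(x):=(x,\Pi_x(\ell))$ in $\R^3$. For a measure $\mu$ on $\R^4$ and $W\subset\R^3$, write $\mu[W]:=\mu\{\ell:\ell([0,1])\subset W\}$. Lebesgue measure is denoted by $|\cdot|$ or $\Leb^n$, and Hausdorff dimension by $\dim$.

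\begin{thm}\label{thm:volume}
Let $\eps>0$, and let $\mu$ be a finite, compactly supported Borel measure on $\R^4$ such that
\begin{equation}\label{eq:convex}
\mu[W]\le C|W|^{1+\eps}\qquad\text{for all convex }W\subset\R^3.
\end{equation}
If a Borel set $K\subset\R^3$ meets $\ell([0,1])$ in positive length for a set of $\ell$ of positive $\mu$-measure, then $|K|>0$.
\end{thm}

With $\eps=0$, condition \eqref{eq:convex} is the convex Wolff axiom, under which the theorem of Wang and Zahl \cite{WZ} gives $\dim K=3$. The lines of a Besicovitch set satisfy it, so Theorem \ref{thm:volume} is false for $\eps=0$.

A guiding principle for such problems (see \cite{Ke}) is that, in the absence of an evident obstruction, a critical family has a union of full dimension and a supercritical family has a union of positive measure. For lines in $\R^3$, the first half is the Wang--Zahl theorem. Theorem \ref{thm:volume} is the second half, which to our knowledge was open.

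Our main result also describes the slices, that is, the sets of lines through a point. For $0<w_1\le w_2$, a \emph{$(w_1,w_2)$-box} is a set $(\bu_0+Q)\times(\bv_0+Q)\subset\R^4$, where $Q$ is a $w_1\times w_2$ rectangle of any orientation.

\begin{thm}\label{thm:main}
Let $s>2$ and $\eps>0$, and let $\mu$ be a finite, compactly supported Borel measure on $\R^4$ such that
\begin{equation}\label{eq:box}
\mu(\mathcal B)\le C(w_1/w_2)^{1+\eps}w_2^{s}\qquad\text{for every $(w_1,w_2)$-box }\mathcal B.
\end{equation}
\begin{enumerate}
\item[(i)] There is $\gamma_0=\gamma_0(s,\eps)>0$ such that $\dim\{x\in\R:\Pi_{x\sharp}\mu\not\ll\Leb^2\}\le1-\gamma_0$.
\item[(ii)] There is a null set $E\subset\R$ such that, for every $x\notin E$ and every Borel set $B$ with $\mu(B)>0$,
\[
\Leb^2\big(\{\bw:\dim(B\cap\Pi_x^{-1}(\bw))\ge s-2\}\big)>0.
\]
\end{enumerate}
\end{thm}

The set $E$ does not depend on $B$, so (ii) is ``strong'' in the sense of Falconer and Mattila \cite{FM}. Again $\eps=0$ is not allowed: the lines lying over a planar Besicovitch set carry a measure that satisfies \eqref{eq:box} with $\eps=0$ and $s=3$, and their union is null. We obtain no explicit value of $\gamma_0$.

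\subsection{Overview and outline}
The $L^2$ method gives positive volume for every family of lines of dimension greater than $3$; see Oberlin \cite{Ob}. Below that threshold, the results we know of concern special families. The restricted projection theorem of Gan, Guo, Guth, Harris, Maldague and Wang \cite{G6} covers sets of dimension greater than $2$ in the hyperplane $u_2=v_1$. Pham, Shen and Tran \cite{PST} study dimension and measure for rotated difference sets, which correspond to product families. The restricted projection theorems of \cite{CSWZ} concern dimension. The general Kakeya estimates \cite{WZ,GWZ}, and the maximal estimate announced in \cite{OAI}, lose an arbitrarily small power of the scale, and so do not by themselves give positive measure.

What is needed is cancellation. We show that a bounded function oscillating at frequency $\delta^{-1}$ cannot correlate with a $\delta^{o(1)}$ fraction of the lines. Suppose that it does. By means of $\Psi_x$, the excess in \eqref{eq:convex} becomes a positive-dimensional set of directions through a typical point. Short segments of the lines are then forced into essentially disjoint flat slabs of thickness $\delta$. We lengthen these slabs by a fixed power of $\delta$ at a time, until \eqref{eq:convex} is violated. The obstacle is that consecutive slabs along a line may twist, as in the $SL_2$ example of Katz and Zahl \cite{KZ}. Lemma \ref{lem:extend} shows that they twist at most at a polynomial rate, and Lemma \ref{lem:rigid} then rules out twisting altogether.

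Several other ideas are borrowed. The slabs are a form of the planiness and graininess of Katz, \L aba and Tao \cite{KLT}. Lemmas \ref{lem:count} and \ref{lem:planar} combine the high--low principle \cite{GSW} with C\'ordoba's argument \cite{Co}. The reduction to a sum-product statement about a bilinear form resembles the last step of \cite{WZs}. Summing Littlewood--Paley pieces in $L^1$ is a standard route to absolute continuity (see \cite{ARW}), and the deduction of slices from rescaled projection estimates follows work of Mattila and Harris surveyed in \cite{Ma2}.

In \S\ref{s:background} we state the two deep theorems that we use, due to Wang--Zahl and to Bourgain, and set up an entropy notation. The cancellation estimate is Lemma \ref{lem:main}, which occupies \S\ref{s:lemmas}; the proof of Lemma \ref{lem:rigid} is postponed to the Appendix. Both theorems are deduced in \S\ref{s:proof}, and \S\ref{s:applications} treats line complexes.

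\section{Background}\label{s:background}

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The \emph{spectrum} of a function is the support of its Fourier transform. Until \S\ref{s:proof}, all lines belong to $[0,1]^4$.

\subsection{Tubes and convex sets}
A $\rho$-tube is the $\rho$-neighborhood of a unit segment. Two $\rho$-tubes are \emph{essentially distinct} if they share at most half of their volume.

\begin{thm}[Wang--Zahl \cite{WZ} Corollary 1.10]\label{thm:wz}
For every $\gamma>0$ there is $K$ with the following property. Let $\mathbb T$ be a nonempty set of essentially distinct $\rho$-tubes in the unit ball of $\R^3$, and suppose that $|T\cap E|\ge\kappa|T|$ for all $T\in\mathbb T$. Then
\[
|E|\ge K^{-1}\rho^\gamma\kappa^K\,\frac{\#\mathbb T\,|T|}{m},\qquad m:=\sup_{W\text{ convex}}\frac{\#\{T\in\mathbb T:T\subset W\}\,|T|}{|W|}.
\]
\end{thm}

We use it as a covering statement. For an interval $J\subset[0,1]$ with $|J|\ge\delta$, put $T(\ell,J):=\ell(J)+\{0\}\times[-\delta,\delta]^2$.

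\begin{lem}\label{lem:cover}
For every $\gamma>0$ there is $K$ with the following property. Given $J$, $\kappa\in(0,1]$ and a measurable set $E\subset\R^3$, there are $O(\delta^{-O(1)})$ convex sets, of total volume at most $K\delta^{-\gamma}\kappa^{-K}|E|$, such that every tube $T=T(\ell,J)$ with $|T\cap E|\ge\kappa|T|$ lies in one of them.
\end{lem}

\begin{proof}
By working separately in boundedly overlapping balls of radius $\sim|J|$ and rescaling, we reduce to $\rho$-tubes in the unit ball with $\rho\sim\delta/|J|$. Take a maximal essentially distinct subfamily $\mathbb T$. For any nonempty $\mathbb T'\subset\mathbb T$, Theorem \ref{thm:wz} provides a convex set $W$ with
\[
0<|W|\le 2K\rho^{-\gamma/2}\kappa^{-K}|E|\cdot\frac{\#\{T\in\mathbb T':T\subset W\}}{\#\mathbb T'}.
\]
Start with $\mathbb T'=\mathbb T$, remove the tubes in $W$, and repeat. The fractions sum to at most $1+\log\#\mathbb T$. Finally, replace each $W$ by $W+C(W-W)$. These sets have comparable volume and also accommodate the tubes outside $\mathbb T$.
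\end{proof}

Let $W$ be a convex set whose projection to the $x$-axis is $J$, and let $W_*\subset\R^2$ be its slice over the midpoint of $J$. By convexity,
\begin{equation}\label{eq:middle}
\text{every slice of $W$ lies in a translate of $2W_*$,\quad and}\quad |W|\sim|J||W_*|.
\end{equation}

\subsection{Multiplicative convolutions}

\begin{thm}[Bourgain \cite{Bo}; see \cite{BD} Proposition 3.2]\label{thm:bourgain}
For every $\eps>0$ there are $k\in\mathbb N$ and $\gamma_1>0$ with the following property. Let $|\tau|\ge1$, and let $\nu_1,\dots,\nu_k$ be measures on $[1,2]$ with $\nu_i(I)\le|I|^\eps$ for all intervals of length $|I|\ge|\tau|^{-1}$. Then
\[
\Big|\int e^{i\tau w_1\cdots w_k}\,d\nu_1(w_1)\cdots d\nu_k(w_k)\Big|\lesssim_\eps|\tau|^{-\gamma_1}.
\]
\end{thm}

\subsection{Refinements and entropy}
In \S\ref{s:lemmas} and the Appendix we work along a sequence $\delta\to0$. Exponents such as $j,t,h,r$ are fixed numbers, and everything else may depend on $\delta$. We write $A\la B$ if $A\le\delta^{-o(1)}B$, uniformly in all other parameters, and $A\approx B$ if $A\la B\la A$. ``A small $\kappa\approx1$'' means a quantity $\delta^{o(1)}$ chosen small compared with the finitely many such quantities already fixed. We pass to subsequences without comment. A statement proved for all sequences holds uniformly over any family of instances, since one may select the worst instance for each $\delta$.

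A set is \emph{substantial} if its measure is $\ga1$. To \emph{refine} a probability space is to condition on a substantial event. A \emph{variable} is a random variable with $\delta^{-O(1)}$ values. A variable $A$ is \emph{regular}, with \emph{entropy} $H(A)$, if it takes $\la\delta^{-H(A)}$ values, each with probability $\la\delta^{H(A)}$. Refinement preserves regularity and entropy. We use three standard facts.

\begin{enumerate}
\item[(E1)] One refinement makes countably many variables regular. Indeed, pigeonhole the dyadic size of the probability of the observed value for the first $n$ variables, where $n\to\infty$ slowly, and take a diagonal subsequence.
\item[(E2)] $H$ is the limit of Shannon entropy divided by $\log(1/\delta)$. Hence $H(B\mid A):=H(A,B)-H(A)$ obeys the chain rule and decreases under further conditioning.
\item[(E3)] With probability $1-o(1)$, the value of $A$ is \emph{typical}: it has probability $\approx\delta^{H(A)}$ and occurs together with $\la\delta^{-H(B\mid A)}$ values of $B$. This follows from Markov's inequality. Conversely, if each value of $A$ occurs with $\la\delta^{-d}$ values of $B$, then $H(B\mid A)\le d$.
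\end{enumerate}

We say that $A$ \emph{determines} $B$ if $H(B\mid A)=0$. By (E3), a refinement then makes $B$ a function of $A$.

\subsection{Notation and conventions}
Points of $\R^3$ are written $(x,y,z)$, and directions are written $\bv=(\theta,b)$. For a number or vector $w$ and $r\in[0,1]$, let $[w]_r$ be the dyadic cube containing $w$ with side length in $[\delta^r,2\delta^r)$.

Whenever new variables are introduced, we refine so that all tuples of variables in use are regular. For tuples involving $[w]_r$, regularity for rational $r$ implies regularity for all $r$, uniformly in $r$, and the entropy is Lipschitz in $r$. \emph{All existence statements in \S\S\ref{ss:lift}--\ref{ss:main} are meant after a refinement.} Only finitely many refinements are made in total.

\section{A few lemmas}\label{s:lemmas}

\subsection{Technical lemmas}
The first lemma limits the number of lines in a plane that can correlate with an oscillating function.

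\begin{lem}\label{lem:count}
Let $F:[0,1]\times\R\to\mathbb C$ satisfy $|F|\la1$, and suppose that each $F(X,\cdot)$ has spectrum in $\{1\le|\zeta|\le4\}$. Let $\kappa\approx1$ and $G(a,c):=\int_0^1F(X,a+cX)\,dX$. Then the part of $\{|G|\ge\kappa\}$ in any disc of radius $M\ge1$ is covered by $\la M$ unit discs.
\end{lem}

\begin{proof}
A shear moves the center of the disc to the origin. Fix a Schwartz function $\chi$ with $\chi(0)=1$ and spectrum in $[-\frac12,\frac12]$. Multiply $F(X,Z)$ by $\chi(\kappa'Z/M)$, for a small $\kappa'\approx1$. This changes $G$ by at most $\kappa/2$ on the disc. Now $\|F\|_2^2\la M$, and the spectrum lies in $\{\frac12\le|\zeta|\le5\}$. By Plancherel's theorem,
\[
\iint|G|^2\,da\,dc\sim\iint|\widehat F(-c\zeta,\zeta)|^2\,dc\,d\zeta\lesssim\|F\|_2^2\la M.
\]
By Bernstein's inequality $G$ has Lipschitz constant $\la1$, and the claim follows.
\end{proof}

The second lemma says that if the correlating lines are parallel within each vertical plane, then many of them are parallel to a single plane.

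\begin{lem}\label{lem:rigid}
Let $r,\eps>0$ and $R=\delta^{-r}$. Let $\rho$ be a probability measure on $[0,1]$ with $\rho(I)\la|I|^\eps$ for all intervals of length $|I|\ge R^{-1}$. Let $U\subset\{(\theta,u):|u|\la1\}$ be substantial for $\rho\times\Leb^1$, and let $c:U\to\R$ satisfy $|c|\la1$. Let $F:[0,1]\times\R^2\to\mathbb C$ satisfy $|F|\la1$, with each $F(X,Y,\cdot)$ having spectrum in $\{R\le|\zeta|\le4R\}$. Suppose that for every $(\theta,u)\in U$,
\begin{equation}\label{eq:parallel}
\Big|\int_0^1F\big(X,\,u+\theta X,\,a+c(\theta,u)X\big)\,dX\Big|\ga1
\end{equation}
for a substantial set of $a$ with $|a|\la1$. Then there are $\alpha,\beta$ with $|\alpha|,|\beta|\la1$ such that $|c(\theta,u)-\alpha-\beta\theta|\la R^{-1}$ on a substantial subset of $U$.
\end{lem}

The proof is in the Appendix.

\subsection{Directions through a point}\label{ss:lift}
For the rest of \S\ref{s:lemmas}, fix $\eps\in(0,\frac12]$. Let $\mu$ be a measure on $[0,1]^4$, and $f$ a real Borel function on $[0,1]\times\R^2$, such that
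\begin{gather}
\mu[W]\le|W|^{1+\eps}\quad\text{for all convex }W,\label{eq:H1}\\
|f|\le1,\qquad f(x,\cdot,\cdot)\text{ has spectrum in }\{|\eta|\le4\delta^{-1},\ \delta^{-1}\le|\zeta|\le4\delta^{-1}\}.\label{eq:H2}
\end{gather}
A \emph{configuration} is a random pair $(\ell,x)$ whose law is $\la\mu\times\Leb^1|_{[0,1]}$. We write
\[
\ell(x)=(x,y,z),\qquad p:=[\ell(x)]_1,\qquad p_t:=[\ell(x)]_t,\qquad J_t:=[x]_t.
\]
A \emph{$t$-variable} is a variable that is a function of $(\ell,J_t)$. By \eqref{eq:H1}, if each value of a variable $A$ confines $\ell([0,1])$ to a convex set of volume $\la\delta^e$, then
\begin{equation}\label{eq:excess}
H(A)\ge(1+\eps)e.
\end{equation}

We assume that there is a configuration for which, surely,
\begin{equation}\label{eq:H3}
\frac1{|J_t|}\int_{J_t}f(\ell(x'))\,dx'\ga1\qquad\text{for all }t\in[0,1].
\end{equation}
This will lead to a contradiction in \S\ref{ss:main}. Lemmas \ref{lem:kakeya} and \ref{lem:planar} do not use \eqref{eq:H3} and hold for every configuration.

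\begin{lem}\label{lem:kakeya}
Let $A$ be a $t$-variable with $J_t$ as a component. There are a number $e$ and a $t$-variable $W$ such that
\[
|W|\approx\delta^e,\qquad H(W\mid A,p)=0,\qquad H(p\mid A,W)=3-e.
\]
Here $W$ is the convex hull of $T(\ell,J_t)$ and some other tubes with the same value of $A$. Moreover, if $(\ell,x')$ is a second configuration on the same space with $x'\in J_t$, and $p':=[\ell(x')]_1$, then
\begin{equation}\label{eq:time}
H(p'\mid A)=H(p\mid A).
\end{equation}
\end{lem}

\begin{proof}
Let $E_A$ be the union of the cubes $p$ that occur with a given value of $A$. By (E3) we may assume that $|E_A|\la\delta^{3-H(p\mid A)}$. The event that $\ell$ lies in $E_A$ for less than a $\kappa$-fraction of $J_t$ has probability $\la\kappa$, and we discard it for a small $\kappa\approx1$. Apply Lemma \ref{lem:cover} to the $2\delta$-neighborhood of $E_A$. Assign each tube to one of the resulting convex sets, and shrink that set to the convex hull of the tubes assigned to it. This defines $W$, and by pigeonholing $|W|\approx\delta^e$.

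The bound on the total volume gives $H(W\mid A)\le H(p\mid A)-(3-e)$. Since $W$ contains a ball of radius $\sim\delta$, we also have $H(p\mid A,W)\le3-e$. Therefore
\[
H(p\mid A)+H(W\mid A,p)=H(W\mid A)+H(p\mid A,W)\le H(p\mid A),
\]
which gives both equalities. Finally $\ell(x')\in W$, so $H(p'\mid A)\le H(W\mid A)+3-e=H(p\mid A)$. The reverse inequality follows by symmetry.
\end{proof}

The lift $\Psi_x$ now converts the excess in \eqref{eq:H1} into entropy of the direction.

\begin{lem}\label{lem:lift}
For all $r\in[0,1]$,
\begin{align}
H([\bv]_r\mid p)&\ge2\eps r,\label{eq:lift}\\
H(p\mid p_t,[\bv]_r)&=3-3t\qquad\text{whenever }2r/\eps\le t\le1.\label{eq:indep}
\end{align}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:kakeya} to the $0$-variable $A=[\ell]_r$. Then $e\ge2r$, so by \eqref{eq:excess},
\[
H(p,A)=H(A,W)+3-e\ge3+\eps e\ge3+2\eps r.
\]
The maps $\Psi_x$ are uniformly bi-Lipschitz, so $(p,[\bv]_r)$ determines $A$. As $H(p)\le3$, this proves \eqref{eq:lift}.

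Next take $A=[\bv]_r$. Then
\[
(1+\eps)e\le H(A,W)=H(A,p)-(3-e)\le2r+e,
\]
so $e\le2r/\eps\le t$. The bounded convex set $W$ contains a ball of radius $\ga\delta^e\ge\delta^t$, and hence $H(p_t\mid A,W)\le3t-e$. It follows that $H(p\mid p_t,A,W)\ge3-3t$, which implies \eqref{eq:indep}.
\end{proof}

\begin{lem}\label{lem:planar}
Let $A$ be a $t$-variable with $J_t$ as a component. Suppose that each value of $A$ comes with affine functions $Y_*,Z_*$ on $\R^3$ and a function $F$ on $J_t\times\R^2$ such that:
\begin{enumerate}
\item[(a)] $|F|\la1$, and $F(x,\cdot,\cdot)$ has spectrum in $\{|\eta|\la1,\ 1\le|\zeta|\le4\}$;
\item[(b)] $|Y_*|\la1$ on $\ell(J_t)$, and $|\nabla Z_*|\la\delta^{-1}$;
\item[(c)] the average of $F(x,Y_*,Z_*)$ along $\ell(J_t)$ has modulus $\ga1$.
\end{enumerate}
Write $Z_*\circ\ell=a+cX$, where $X\in[0,1]$ is the affine parameter on $J_t$, and let $N:=(\lfloor a\rfloor,\lfloor c\rfloor)$. Then $(A,p)$ determines $N$.
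\end{lem}

\begin{proof}
By Bernstein's inequality, (c) survives rounding the coefficients of $Y_*\circ\ell$ to a small precision $\approx1$. There are $\la1$ outcomes, so we may assume that the rounded function depends only on $A$. Let $\mathcal N$ be the set of values of $N$ that occur with a given value of $A$. By Lemma \ref{lem:count}, $\mathcal N$ has $\la M$ points in any disc of radius $M\ge1$. Its diameter is $\la\delta^{-1}$. Regard its elements as affine functions of $X$. For $N\in\mathcal N$ and $1\le K\la1$,
\[
\int_0^1\#\{N'\in\mathcal N:|N'(X)-N(X)|\le K\}\,dX\lesssim\sum_{N'\in\mathcal N}\frac{K}{1+|N-N'|}\la1.
\]
The law of $(\ell,x)$ is $\la\mu\times\Leb^1$, so by Markov's inequality we may assume that the integrand is $\la1$ at the actual time $x$. By (b), for a suitable $K$ it counts every value of $N$ that occurs with the given $(A,p)$.
\end{proof}

For $j,t\ge0$ with $j+t\le1$, define the \emph{base}
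\[
B_{j,t}:=(J_t,[\theta]_j,[y_0]_{j+t}),
\]
where $y_0$ is the $y$-coordinate of $\ell$ at the left endpoint of $J_t$. It is a $t$-variable determined by $(p,[\theta]_j)$. It confines the $(x,y)$-projection of $\ell(J_t)$ to a parallelogram $\{x\in J_t,\ |y-y_B(x)|\lesssim\delta^{j+t}\}$ with $y_B$ affine, which we also call the base.

Apply Lemma \ref{lem:planar} with $A=B_{r,1-r}$, $Y_*=(y-y_B(x))/\delta$ and $Z_*=z/\delta$, taking for $F$ the function $f$ in these coordinates. It shows that $(p,[\theta]_r)$ determines $[b]_r$. Thus \eqref{eq:lift} becomes
\begin{equation}\label{eq:theta}
H([\theta]_r\mid p)\ge2\eps r,\qquad 0\le r\le1.
\end{equation}

Call $j\in[0,1]$ \emph{good} if
\[
H([\theta]_{j+m}\mid p,[\theta]_j)\ge\eps m\qquad\text{for }0\le m\le1-j.
\]
By \eqref{eq:theta}, $0$ is good. For $j_0\in(0,1]$, any minimizer $j$ of $H([\theta]_j\mid p)-\eps j$ on $[j_0,1]$ is good. The minimum is at most $j_0$ and at least $\eps j$. Hence
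\begin{equation}\label{eq:good}
\text{there is a good }j\in[j_0,j_0/\eps].
\end{equation}

\subsection{Planks}

\begin{defn}
Let $j,t\ge0$ and $j+t\le h\le1$. A \emph{$(j,t,h)$-plank} is a $t$-variable $P=(B_{j,t},L)$, where $L=L(x,y)$ is an affine function, such that
\[
|\nabla L|\la1,\qquad |z-L(x,y)|\la\delta^h\ \text{ on }\ell(J_t),\qquad H(P\mid p,[\theta]_j)=0.
\]
Counting cubes gives $H(p\mid P)\le(1-t)+(1-j-t)+(1-h)$. The plank is \emph{full} if equality holds.
\end{defn}

Informally, among lines with a common value of $[\theta]_j$, the planks are disjoint, and a full plank is filled by its own segments. A $(j,t,j+t)$-plank always exists: let $L$ be the affine function of $x$ obtained by rounding $b$ to precision $\delta^j$, and the initial value of $z$ on $J_t$ to precision $\delta^{j+t}$.

\begin{lem}\label{lem:fill}
If $j$ is good and there is a $(j,t,h)$-plank, then there is a full $(j,t,h')$-plank with $h'\ge h$.
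\end{lem}

\begin{proof}
Apply Lemma \ref{lem:kakeya} to the given plank $P$. By pigeonholing, the middle slice $W_*$ has $y$-extent $\approx\delta^g$ and area $\approx\delta^{g+h'}$. It contains a $\delta$-square and lies in the region described by $P$. Therefore $j+t\le g\le1$ and $h\le h'\le1$.

By \eqref{eq:middle}, $W$ determines $[\theta]_{g-t}$. But $(p,[\theta]_j)$ determines $W$ and $j$ is good, so $g=j+t$.

Let $\beta$ be the slope of a chord joining points of $W_*$ with extreme $y$-coordinates. The $z$-extent of $W_*$ is $\la\delta^{j+t}$, so $|\beta|\la1$. The function $z-\beta y$ varies by $\la\delta^{h'}$ on $W_*$, and hence on each slice of $W$. Choose one of the segments in $W$, and let $L'$ be the affine function that equals $z$ along it and has $\partial_yL'=\beta$. Then $(B_{j,t},L')$ is a $(j,t,h')$-plank. It is full because it is a function of $(P,W)$, and $H(p\mid P,W)=3-t-g-h'$.
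\end{proof}

Put $C_0:=1+4/\eps$. The next lemma bounds the rate at which planks thicken as they lengthen.

\begin{lem}\label{lem:extend}
Suppose that $j$ is good and that there is a $(j,t,h)$-plank.
\begin{enumerate}
\item[(a)] For $0\le\sigma\le t$, there is a full $(j,t-\sigma,h')$-plank with $h'\ge h-C_0\sigma$.
\item[(b)] $h\le C_0(j+t)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{lem:fill} we may assume that the given plank $P=(B_{j,t},L)$ is full, and we need not check that the new one is full. Let $(\ell,x')$ be a copy of $(\ell,x)$, conditionally independent given $(\ell,J_{t-\sigma})$. Denote its variables by $P',L',p'$. Refine this product space so that
\[
|\partial_y(L-L')|+\delta^{h-j-t}\approx\delta^{h-j-t-m}
\]
for some $m\in[0,h-j-t]$. Along $\ell(J_{t-\sigma})$, both $|z-L|$ and $|z-L'|$ are $\la\delta^{h-\sigma}$. Hence
\begin{equation}\label{eq:close}
|L-L'|\la\delta^{h-\sigma}\ \text{ along }\ell(J_{t-\sigma}),\qquad |L-L'|\la\delta^{h-m-\sigma}\ \text{ on }B_{j,t-\sigma}.
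\end{equation}
Round the values of $L'$ at three corners of $B_{j,t-\sigma}$ to multiples of $\delta^{h-m-\sigma}$. Call the resulting affine function $L^-$, and let $Q:=(B_{j,t-\sigma},L^-)$. Then $|\nabla L^-|\la1$, and each of $P$ and $P'$ determines $Q$.

We estimate $H(P'\mid P)$ in two ways. The pair $(Q,p')$ determines $P'$, the plank $P'$ is full, and the region described by $Q$ is $\approx\delta^{-m-3\sigma}$ times larger than that described by $P'$. Thus
\[
H(P'\mid P)\le H(P'\mid Q)=H(p'\mid Q)-H(p'\mid P')\le m+3\sigma.
\]
Suppose that $m>0$, and let $k:=j+t+m-\sigma\in[0,1]$. By the first bound in \eqref{eq:close}, the pair $(P,P')$ locates the $y$-coordinate of $\ell$ to within $\la\delta^k$ throughout $J_{t-\sigma}$. So $(P,P',[x]_1)$ determines $[y]_k$ and $[\theta]_{j+m}$. Consequently
\[
H(P'\mid P)\ge H([y]_k\mid P,[x]_1)+H([\theta]_{j+m}\mid P,p)\ge(m-\sigma)+\eps m.
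\]
Here the first term is at least $k-j-t$ because $P$ is full, and the second is at least $\eps m$ because $j$ is good. Therefore $m\le4\sigma/\eps$.

By Fubini's theorem, we can choose a value of $L'$ for each $(\ell,J_{t-\sigma})$ so that \eqref{eq:close} holds on a substantial event of the original space. There $Q$ is a $(t-\sigma)$-variable determined by $P$, and so it is a $(j,t-\sigma,h-m-\sigma)$-plank.

(b) By (a) there is a full $(j,0,h')$-plank $Q$ with $h'\ge h-C_0t$. By \eqref{eq:excess},
\[
(1+\eps)(j+h')\le H(Q)=H(p,[\theta]_j)-H(p\mid Q)\le2j+h'.
\]
Hence $h'\le j/\eps$.
\end{proof}

We now return to $f$. Given a $(0,t,h)$-plank $P=(B_{0,t},L)$, put $r:=1-h$ and $R:=\delta^{-r}$. Introduce the \emph{local coordinates}
\[
X:=\frac{x-x_B}{|J_t|},\qquad Y:=\frac{y-y_B(x_B)}{|J_t|},\qquad Z:=\frac{z-L(x,y)}{\delta^h},
\]
where $x_B$ is the left endpoint of $J_t$. The segment $\ell(J_t)$ becomes
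\[
Y=u+\theta X,\qquad Z=a+cX,\qquad 0\le X\le1,
\]
with $|u|,|a|,|c|\la1$.

\begin{lem}\label{lem:smooth}
Let $P$ be a $(0,t,h)$-plank.
\begin{enumerate}
\item[(a)] There is a function $F$, depending only on $P$, such that $|F|\lesssim1$, each $F(X,\cdot,\cdot)$ has spectrum in $\{|\eta|\la R,\ R\le|\zeta|\le4R\}$, and
\begin{equation}\label{eq:local}
\Big|\int_0^1F(X,u+\theta X,a+cX)\,dX\Big|\ga1.
\end{equation}
\item[(b)] If $1-h\le j\le1-t$, then there is a $(j,t,1)$-plank.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In local coordinates, $f$ has spectrum in $\{|\eta|\la\delta^{t-1},\ R\le|\zeta|\le4R\}$. A Littlewood--Paley decomposition in $Y$ splits it into one bounded piece with $|\eta|\le4R$ and $O(\log\delta^{-1})$ bounded pieces with $M\le|\eta|\le4M$, where $R\le M\la\delta^{t-1}$. By \eqref{eq:H3} and pigeonholing, one piece $F$ satisfies \eqref{eq:local}. We are done unless $M\approx R\delta^{-g}$ with $g>0$.

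In that case, divide $J_t$ into dyadic intervals of length $\sim\delta^{t+r}$. On a substantial fraction of them, the average of $F$ along $\ell$ has modulus $\ga1$. Choose $x'$ uniformly from these intervals. Then $(\ell,x')$ is a configuration. Let $n$ be the integer part of $RZ\circ\ell$ at the left endpoint of $[x']_{t+r}$. Apply Lemma \ref{lem:planar} to $(\ell,x')$ at level $t+r$, with
\[
A=(P,[x']_{t+r},n),\qquad Y_*=RZ-n,\qquad Z_*=MY.
\]
Here $(P,p')$ determines $A$, and $N$ determines $[\theta]_g$. Thus $H([\theta]_g\mid P,p')=0$. By \eqref{eq:time}, applied to $P$ and to $(P,[\theta]_g)$, also $H([\theta]_g\mid P,p)=0$. Since $p$ determines $P$, this contradicts \eqref{eq:theta}.

(b) Apply Lemma \ref{lem:planar} to $F$ with $A=(P,B_{j,t})$, $Y_*=R(y-y_B(x))/|J_t|$ and $Z_*=RZ$, where $y_B$ now belongs to $B_{j,t}$. We have $|Y_*|\lesssim R\delta^j\le1$ on the segment. So $(p,[\theta]_j)$ determines $N$, and $L+\delta N(X)$ defines the required plank.
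\end{proof}

The last lemma uses a long, thick plank to verify the hypothesis of Lemma \ref{lem:rigid}.

\begin{lem}\label{lem:flatten}
Let $j$ be good. Suppose that there are a full $(0,t,h)$-plank $P$ and a full $(j,t',h')$-plank $P'$ with
\[
h'\le h,\qquad h'-t'\ge1-t,\qquad 1-h\le j\le\eps t/4.
\]
Then there is a $(0,t,1)$-plank.
\end{lem}

\begin{proof}
We may assume that $r=1-h>0$. Use the local coordinates of $P$ and the function $F$ from Lemma \ref{lem:smooth}. The integral in \eqref{eq:local} has Lipschitz constant $\la R$ in $(\theta,u,a,c)$. Fix a grid of spacing $\approx R^{-1}$ so fine that \eqref{eq:local} holds throughout the grid cell containing $(\theta,u,a,c)$. Let $\bar\theta,\bar u,\bar a,\bar c$ be the four parameters rounded down to this grid.

\textsc{Step 1.} We show that the slope $\bar c$ does not depend on the fine position of $z$. Let $q:=([x]_1,[y]_1,[z]_h)$. Since $h'\le h$, fullness of $P'$ gives $H(p\mid q,P')\ge r$. On the other hand, $H(p\mid q,[\theta]_j)\le r$. By the chain rule,
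\[
H(P'\mid q,[\theta]_j)=H(P'\mid p,[\theta]_j)=0.
\]
In the same way, $q$ determines $P$.

The derivative of $z-L'$ along $\ell$ is $\la\delta^{h'-t'}\le\delta^{1-t}$ in modulus. Therefore
\[
|c-\alpha_1-\beta_1\theta|\la R^{-1},\qquad\text{where }(\alpha_1,\beta_1):=|J_t|\delta^{-h}\nabla(L'-L).
\]
As $|c|\la1$, the pair $(P,P')$ locates $\theta$ to within $\la|\beta_1|^{-1}$. This pair is determined by $(p,[\theta]_j)$ and $j$ is good, so after pigeonholing $|\beta_1|\la\delta^{-j}$. Since $r\le j$, we conclude that
\begin{equation}\label{eq:det}
(q,[\theta]_{2j})\text{ determines }(P,\bar\theta,\bar u,\bar c).
\end{equation}

\textsc{Step 2.} We claim that
\begin{equation}\label{eq:three}
H(\bar a\mid P,\bar\theta,\bar u,\bar c)=r,\qquad H(\bar c\mid P,\bar\theta,\bar u)=0,\qquad H(\bar u\mid P,\bar\theta)=r.
\end{equation}
By \eqref{eq:indep}, $H(p\mid p_t,[\theta]_{2j})=3-3t$. Since $q$ determines $p_t$ and $H(q\mid p_t)\le3-3t-r$, this gives $H(p\mid q,[\theta]_{2j})\ge r$. Now $(q,P,\bar a,\bar c)$ determines $p$, so the first equality follows from \eqref{eq:det}.

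Lemma \ref{lem:count}, applied to $F(X,\bar u+\bar\theta X,Z/R)$ with $M\approx R$, gives $H(\bar a,\bar c\mid P,\bar\theta,\bar u)\le r$. This proves the second equality.

For the third, \eqref{eq:indep} gives $H(\bar\theta\mid p_t)=H(\bar\theta\mid p)$. Since $p$ determines $P$ and $P$ determines $p_t$, both sides equal $H(\bar\theta\mid P)$. Hence $H(p\mid P,\bar\theta)=H(p\mid P)=2(1-t)+r$. Counting cubes gives $H(p\mid P,\bar\theta,\bar u)\le2(1-t)$, and the third equality follows.

\textsc{Step 3.} Refine so that $\bar c$ is a function of $(P,\bar\theta,\bar u)$. Fix a typical value of $P$, and let $\rho$ be the conditional law of $\bar\theta$. By \eqref{eq:theta}, $H([\theta]_g\mid P)\ge2\eps g$ for all $g$. So $\rho(I)\la|I|^\eps$ whenever $|I|\ge R^{-1}$.

Retain the pairs $(\bar\theta,\bar u)$ for which $(P,\bar\theta)$ and $(P,\bar\theta,\bar u)$ are typical. For most values of $P$, they carry at least half of the conditional probability. By \eqref{eq:three}, each retained pair has conditional probability $\approx\rho(\{\bar\theta\})R^{-1}$ and occurs with $\ga R$ values of $\bar a$. Let $U$ consist of the retained pairs, with $\bar u$ thickened to its grid interval.

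Lemma \ref{lem:rigid} applies to $U$ and $\bar c$. It gives $\alpha,\beta$, depending only on $P$, with $|c-\alpha-\beta\theta|\la R^{-1}$ on a substantial event. On that event, $Z-\alpha X-\beta Y$ stays within $\la R^{-1}$ of $a':=R^{-1}\lfloor R(a-\beta u)\rfloor$ along the segment. Thus $(P,p)$ determines $a'$, and $L+\delta^h(a'+\alpha X+\beta Y)$ defines a $(0,t,1)$-plank.
\end{proof}

\subsection{The main lemma}\label{ss:main}

\begin{lem}\label{lem:main}
For every $\eps\in(0,\frac12]$ there is $\gamma_0\in(0,1)$ such that, whenever $0<\delta<1$ and $\mu,f$ satisfy \eqref{eq:H1} and \eqref{eq:H2},
\[
\Big|\iint_0^1f(\ell(x))\,dx\,d\mu(\ell)\Big|\lesssim_\eps\delta^{\gamma_0}.
\]
\end{lem}

\begin{proof}
\textsc{Step 1.} The total mass of $\mu$ is $O(1)$. So if the lemma fails, then along some sequence $\delta\to0$ the integral is $\ga1$, after a change of sign. There is then $\kappa\approx1$ such that $\int_0^1f(\ell(x))\,dx\ge2\kappa$ for a substantial set of $\ell$. For such a line, remove all dyadic intervals on which $f\circ\ell$ has average less than $\kappa$. They contribute at most $\kappa$ to the integral, so the remaining set has length at least $\kappa$. The normalized restriction of $\mu\times\Leb^1$ to the remaining pairs is a configuration satisfying \eqref{eq:H3}. All the preceding lemmas therefore apply.

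\textsc{Step 2.} Let $\sigma:=1/(100C_0^5)$. We claim that if there is a $(0,t_0,1)$-plank, then there is a $(0,t_0-\sigma,1)$-plank. This will finish the proof: a $(0,1,1)$-plank exists, whereas Lemma \ref{lem:extend}(b) forces $t_0\ge1/C_0$.

Put $t:=t_0-\sigma$ and $t_1:=t-2C_0\sigma$. By Lemma \ref{lem:extend}(a), there are a full $(0,t,h)$-plank and a $(0,t_1,h_1)$-plank with
\[
h\ge1-C_0\sigma,\qquad h_1\ge1-3C_0^2\sigma.
\]
By \eqref{eq:good}, there is a good $j\in[3C_0^2\sigma,C_0^3\sigma]$. It satisfies $1-h\le j\le\eps t/4$. Let $t_2:=\min\{t_1,1-j\}$. There is a $(j,t_2,1)$-plank: this follows from Lemma \ref{lem:smooth}(b) if $t_2=t_1$, and it is automatic if $t_2=1-j$.

\textsc{Step 3.} Starting from this plank, apply Lemma \ref{lem:extend}(a) repeatedly with step $\sigma$. This produces full $(j,t',h')$-planks in which $t'$ falls by $\sigma$, and $h'$ by at most $C_0\sigma$, at each step. While $h'>1-C_0\sigma$, Lemma \ref{lem:extend}(b) gives $t'\ge1/(2C_0)-j\ge\sigma$, so another step is possible. We therefore reach a full $(j,t',h')$-plank with
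\[
t'\le t_1,\qquad 1-2C_0\sigma\le h'\le1-C_0\sigma.
\]
Then $h'\le h$ and $h'-t'\ge1-t$, and Lemma \ref{lem:flatten} proves the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

\subsection{Absolute continuity}
This part needs only \eqref{eq:convex}.

\begin{thm}\label{thm:weak}
Let $\mu$ be as in Theorem \ref{thm:volume}. There is $\gamma_0=\gamma_0(\eps)>0$ such that
\[
\dim\{x\in[0,1]:\Pi_{x\sharp}\mu\not\ll\Leb^2\}\le1-\gamma_0.
\]
\end{thm}

\begin{proof}
After translating and dilating $\R^4$, decreasing $\eps$ and multiplying $\mu$ by a constant, we may assume that $\mu$ lives on $[0,1]^4$ and satisfies \eqref{eq:H1}. Fix a real Schwartz function $\varphi$ on $\R$ with $\widehat\varphi=1$ on $[-2,2]$ and spectrum in $[-4,4]$. Put $\varphi_\delta:=\delta^{-1}\varphi(\cdot/\delta)$ and
\[
k_\delta:=\varphi_\delta\otimes\varphi_\delta-\varphi_{2\delta}\otimes\varphi_{2\delta}=\varphi_\delta\otimes(\varphi_\delta-\varphi_{2\delta})+(\varphi_\delta-\varphi_{2\delta})\otimes\varphi_{2\delta}.
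\]
The first summand on the right has spectrum as in \eqref{eq:H2}. So does the second after $y$ and $z$ are exchanged, which preserves \eqref{eq:H1}. By duality and Lemma \ref{lem:main},
\begin{equation}\label{eq:L1}
\int_0^1g_\delta(x)\,dx\lesssim\delta^{\gamma_0},\qquad\text{where }g_\delta(x):=\|k_\delta*\Pi_{x\sharp}\mu\|_{L^1(\R^2)}.
\end{equation}
The function $g_\delta$ has Lipschitz constant $O(\delta^{-1})$. For $\gamma>0$, the set $\{g_\delta\ge\delta^\gamma\}$ is therefore covered by $O(\delta^{\gamma_0-1-2\gamma})$ intervals of length $\delta$. The points lying in this set for infinitely many dyadic $\delta$ form a set of dimension at most $1-\gamma_0+2\gamma$. At every other $x$ the sum of $g_\delta(x)$ over dyadic $\delta$ converges, so $\Pi_{x\sharp}\mu\in L^1$. Now let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
If $|K|=0$, then almost every slice $K_x$ has area zero. By Theorem \ref{thm:weak},
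\[
\int|\{x\in[0,1]:\ell(x)\in K\}|\,d\mu(\ell)=\int_0^1\Pi_{x\sharp}\mu(K_x)\,dx=0.\qedhere
\]
\end{proof}

\subsection{The slices}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition \eqref{eq:box} is preserved, up to its constant, by translations, dilations and the shears $(\bu,\bv)\mapsto(\bu+n\bv,\bv)$. So we may assume that $x\in[0,1]$ and that $\mu$ lives on $[0,1)^4$. We may also assume that $\eps\le\min\{\frac12,\frac{s-2}2\}$.

By \eqref{eq:middle}, the lines of $[0,1]^4$ with $\ell([0,1])\subset W$ lie in a $(w_1,w_2)$-box with $w_1w_2\lesssim|W|$ and $w_2\lesssim1$. Hence \eqref{eq:box} implies \eqref{eq:convex}, and (i) follows from Theorem \ref{thm:weak}.

For a measure $\nu$ satisfying \eqref{eq:H1}, let $\|\nu\|$ be its mass and $D_\nu(x,\cdot)$ the density of $\Pi_{x\sharp}\nu$. We claim that for each $\gamma\in(0,1)$ there is $\gamma'>0$ such that, for $0<\lambda<1$,
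\begin{equation}\label{eq:tail}
\int_{\{D_\nu>\lambda^{-\gamma}\}}D_\nu\lesssim\lambda^{\gamma'}\|\nu\|\qquad\text{whenever }\|\nu\|\ge\lambda^3.
\end{equation}
Let $\delta:=\lambda^{4/\gamma_0}$, and let $\widetilde D(x,\bw)$ be the average of $D_\nu(x,\cdot)$ over $\bw+[-\delta,\delta]^2$. Summing \eqref{eq:L1} over dyadic scales, with Bernstein's inequality at scales above $\delta$, gives $\|D_\nu-\widetilde D\|_1\lesssim\delta^{\gamma_0}=\lambda^4$. So the part of the integral in \eqref{eq:tail} outside $S:=\{\widetilde D>\lambda^{-\gamma}/2\}$ is $\lesssim\lambda\|\nu\|$.

By Markov's inequality for averages over squares of twice the size, the set $S+\{0\}\times[-\delta,\delta]^2$ has volume $\lesssim\lambda^\gamma\|\nu\|$. Apply Lemma \ref{lem:cover} to this set and to the lines that spend time at least $\kappa$ in $S$. Since $\nu[W]\lesssim|W|$, we obtain, for some $K=K(\gamma,\eps)$,
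\[
\int_SD_\nu=\int|\{x:\ell(x)\in S\}|\,d\nu(\ell)\lesssim\big(\kappa+\lambda^{2\gamma/3}\kappa^{-K}\big)\|\nu\|.
\]
Taking $\kappa=\lambda^{\gamma/(3K)}$ proves \eqref{eq:tail}.

Let $Q\subset[0,1)^4$ be a dyadic cube of side $\lambda$, and let $D_Q(x,\cdot)$ be the density of $\Pi_{x\sharp}(\mu|_Q)$. Blow $Q$ up to the unit cube and multiply the image of $\mu|_Q$ by $\lambda^{-s}$. The resulting measure $\nu$ satisfies \eqref{eq:box} with the same constant. After dividing $\mu$ by a constant, we may therefore assume that every such $\nu$ satisfies \eqref{eq:H1}. At corresponding points, $D_\nu=\lambda^{2-s}D_Q$. The cubes with $\|\nu\|<\lambda^3$ have total $\mu$-measure at most $\lambda^{s-1}$. Hence, summing over all cubes of side $\lambda$,
\[
\sum_Q\int_{\{D_Q>\lambda^{s-2-\gamma}\}}D_Q\lesssim\lambda^{\gamma'}+\lambda.
\]
By the Borel--Cantelli lemma and Fubini's theorem, there is a null set $E$ such that the following holds for $x\notin E$. The measure $\Pi_{x\sharp}\mu$ is absolutely continuous, and for $\mu$-a.e.\ $\ell$ and every $\gamma>0$,
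\[
D_Q(x,\Pi_x(\ell))\le\lambda^{s-2-\gamma}
\]
for all sufficiently small dyadic cubes $Q\ni\ell$.

Fix $x\notin E$ and disintegrate $\mu$ over $\Pi_x$ into probability measures $\mu_{x,\bw}$ on the fibers. For $\Pi_{x\sharp}\mu$-a.e.\ $\bw$, we have $\mu_{x,\bw}(Q)=D_Q(x,\bw)/D_\mu(x,\bw)$ for all dyadic $Q$. By the mass distribution principle, for almost every such $\bw$, each Borel set of positive $\mu_{x,\bw}$-measure has dimension at least $s-2$. If $\mu(B)>0$, then $\mu_{x,\bw}(B)>0$ on a set of $\bw$ of positive $\Pi_{x\sharp}\mu$-measure, and hence of positive area. This proves (ii).
\end{proof}

\section{Applications}\label{s:applications}

\subsection{Line complexes}
A \emph{line complex} is a hypersurface $\Sigma=\{G=0\}$ in the space of lines. We take $G$ to be $C^1$ on an open subset of $\R^4$, and call $\Sigma$ \emph{nondegenerate} if $\det(\nabla_{\bu}G,\nabla_{\bv}G)\ne0$ on $\Sigma$. Inside such a complex, a hypothesis on dimension is enough.

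\begin{cor}
Let $\Sigma$ be a nondegenerate line complex, let $s>2$, and let $A\subset\Sigma$ be a Borel set with $0<\mathcal H^s(A)<\infty$. There is a null set $E\subset\R$ such that, for every $x\notin E$ and every Borel set $B\subset A$ with $\mathcal H^s(B)>0$,
\[
\Leb^2\big(\{\bw:\dim(B\cap\Pi_x^{-1}(\bw))=s-2\}\big)>0.
\]
In particular, the lines of any Borel subset of $\Sigma$ of dimension greater than $2$ have a union of positive volume.
\end{cor}

\begin{proof}
As in \cite{FM,Bu}, the upper density theorem writes $\mathcal H^s|_A$ as a countable sum of measures $\mu_i$ with $\mu_i(B(\ell,w))\lesssim_iw^s$. We may take each of them to live in a ball on which $\nabla G$ is nearly constant.

Consider a $(w_1,w_2)$-box whose rectangle has long direction $\mathbf e$. By nondegeneracy, one of $|\mathbf e\cdot\nabla_{\bu}G|$ and $|\mathbf e\cdot\nabla_{\bv}G|$ is $\gtrsim_i1$ on the ball. So on that part of $\Sigma$, one of the two long coordinates of the box is a Lipschitz function of the other three coordinates. Its intersection with the box is therefore covered by $O_i(w_2/w_1)$ balls of radius $w_1$. Thus $\mu_i$ satisfies \eqref{eq:box} with $\eps=s-2$.

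Let $E$ be the union of the exceptional sets from Theorem \ref{thm:main}(ii). Every $B$ as above has $\mu_i(B)>0$ for some $i$, which gives the lower bound. The upper bound holds for every $x$ and almost every $\bw$ by \cite{Ma1} Theorem 7.7. The last assertion follows from Fubini's theorem, since a Borel set of dimension greater than $s$ has a compact subset of positive finite $\mathcal H^s$-measure.
\end{proof}

The threshold $2$ cannot be lowered, because $\Pi_x$ is Lipschitz. For $G=u_2-v_1$, the projections are $(w_1,w_2,w_3)\mapsto(w_1+xw_2,w_2+xw_3)$, and positivity of their area is the model case of the theorem in \cite{G6}.

\section*{Appendix. Proof of Lemma \ref{lem:rigid}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Write $U_\theta:=\{u:(\theta,u)\in U\}$. The hypotheses of the lemma pass to every substantial subset of $U$, so Steps 1--3 can be applied to any such subset.

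\textsc{Step 1.} We reduce to a single frequency. As in Lemma \ref{lem:count}, multiply $F$ by $\chi(\kappa Z)$ for a small $\kappa\approx1$. Also restrict it to the relevant range $|Y|\la1$. Then \eqref{eq:parallel} persists, $\|F\|_2\la1$, and $|\zeta|\sim R$ on the spectrum. Square \eqref{eq:parallel}, integrate, and apply Plancherel's theorem in $a$. Comparing the result with $\|F\|_2^2$, we find $\zeta$ with $|\zeta|\sim R$ and a unit vector $\Phi\in L^2([0,1]\times\R)$ such that
\begin{equation}\label{eq:single}
\int_U\Big|\int_0^1\Phi(X,u+\theta X)e^{i\zeta c(\theta,u)X}\,dX\Big|^2\,du\,d\rho(\theta)\ga1.
\end{equation}

\textsc{Step 2.} We compare two directions. Define isometries $S_\theta:L^2(U_\theta)\to L^2([0,1]\times\R)$ by
\[
S_\theta g(X,u+\theta X):=g(u)e^{-i\zeta c(\theta,u)X}.
\]
Then \eqref{eq:single} says that $\int\|S_\theta^*\Phi\|^2\,d\rho\ga1$. Hence $\|\int S_\theta S_\theta^*\Phi\,d\rho\|^2\ga1$, and so $\iint\|S_{\theta'}^*S_\theta\|\,d\rho\,d\rho\ga1$. By the hypothesis on $\rho$, there is $\kappa\approx1$ such that a substantial set of pairs $(\theta,\theta')$ satisfies $|\theta-\theta'|\ge\kappa$ and $\|S_{\theta'}^*S_\theta\|\ge\kappa$.

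Fix such a pair. Put $\lambda:=(\theta-\theta')^{-1}$, $c=c(\theta,u)$ and $c'=c(\theta',u')$. The kernel of $S_{\theta'}^*S_\theta$ is
\[
|\lambda|\,\mathbf 1_{[0,1]}\big(\lambda(u'-u)\big)\,e^{i\lambda\zeta(c-c')(u-u')}.
\]
Replace the indicator by a trapezoidal function of slope $\la1$, steep enough that the Hilbert--Schmidt error is at most $\kappa/2$. Its Fourier transform has $L^1$ norm $\la1$. Apply Fourier inversion, and discard unimodular factors depending only on $u$ or only on $u'$. We find that the operator $\mathcal K$ with kernel
\[
e^{-i\lambda\zeta\,\omega((u,c),(u',c'))},\qquad\text{where }\omega\big((u,c),(u',c')\big):=cu'+c'u,
\]
has norm $\ga1$.

Let $\Gamma_\theta$ be the image of $\Leb^1|_{U_\theta}$ under $u\mapsto(u,c(\theta,u))$. Let $\Delta_\theta$ be the convolution of $\Gamma_\theta$ with its reflection in the origin. Since $\|\mathcal K\|^4\le\operatorname{tr}(\mathcal K\mathcal K^*)^2$,
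\begin{equation}\label{eq:four}
\iint e^{i\lambda\zeta\omega(\bq,\bq')}\,d\Delta_\theta(\bq)\,d\Delta_{\theta'}(\bq')\ga1.
\end{equation}
Now convolve every $\Gamma_\theta$ with the uniform probability measure on $\{0\}\times[0,\kappa'/R]$. For a small $\kappa'\approx1$, \eqref{eq:four} persists. Each $\Delta_\theta$ is then a function supported in $\{|\bq|\la1\}$, and
\[
0\le\Delta_\theta\la R,\qquad\|\Delta_\theta\|_1\la1,\qquad\widehat{\Delta_\theta}\ge0.
\]

\textsc{Step 3.} We iterate \eqref{eq:four}. For $\lambda\ne0$, let
\[
\mathcal F_\lambda g(\bq):=\frac{|\lambda\zeta|}{2\pi}\int_{\R^2}e^{i\lambda\zeta\omega(\bq,\bq')}g(\bq')\,d\bq'.
\]
These operators are unitary on $L^2(\R^2)$. By Fourier inversion,
\[
\mathcal F_\lambda^*=\mathcal F_{-\lambda},\qquad\mathcal F_\lambda\mathcal F_{\lambda'}g(\bq)=\Big|\frac\lambda{\lambda'}\Big|\,g\Big(-\frac{\lambda}{\lambda'}\bq\Big),\qquad\mathcal F_\lambda\mathcal F_{\lambda'}\mathcal F_{\lambda''}=\mathcal F_{-\lambda\lambda''/\lambda'}.
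\]
On $L^2(\rho;L^2(\R^2))$, define
\[
(\mathcal Tg)_\theta:=\int_{|\theta-\theta'|\ge\kappa}\mathcal F_{1/(\theta-\theta')}\,g_{\theta'}\,d\rho(\theta').
\]
This is a self-adjoint contraction, and $\mathcal T^2$ preserves nonnegativity. Let $\phi_\theta:=\kappa''R^{-1/2}\Delta_\theta$, with $\kappa''\approx1$ chosen so that $\|\phi\|\le1$. Then $\phi\ge0$ and $\psi:=\mathcal T\phi\ge0$. By \eqref{eq:four}, $\langle\psi,\phi\rangle\ga1$, since the remaining pairs $(\theta,\theta')$ contribute nonnegatively.

Put $\xi:=\min\{\phi,\psi\}$. From $\phi\psi\le\xi(\phi+\psi)$ we get $\|\xi\|\ga1$. Also $\|\mathcal T\xi\|\ge\langle\mathcal T\xi,\phi\rangle=\langle\xi,\psi\rangle\ge\|\xi\|^2$. Let $k$ be the integer from Theorem \ref{thm:bourgain}. By positivity, and by Jensen's inequality for the spectral measure of $\xi$,
\[
\langle\mathcal T^{2k+1}\phi,\phi\rangle=\langle\mathcal T^{2k}\psi,\phi\rangle\ge\langle\mathcal T^{2k}\xi,\xi\rangle\ge\|\mathcal T\xi\|^{2k}\ga1.
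\]
Written out, this says that
\begin{equation}\label{eq:chain}
\Big|\int|\Lambda|\iint e^{i\Lambda\zeta\omega(\bq,\bq')}\Delta_{\theta_0}(\bq)\Delta_{\theta_{2k+1}}(\bq')\,d\bq\,d\bq'\,d\rho(\theta_0)\cdots d\rho(\theta_{2k+1})\Big|\ga1,
\end{equation}
where consecutive $\theta_i$ are at least $\kappa$ apart and
\[
\Lambda:=\frac{w_1\cdots w_k}{\theta_{2k}-\theta_{2k+1}},\qquad w_i:=\frac{\theta_{2i}-\theta_{2i-1}}{\theta_{2i-2}-\theta_{2i-1}}.
\]

We may discard the tuples in which some $|\theta_{2i}-\theta_{2i-2}|$ is below a small threshold $\approx1$. Fix $\bq$, $\bq'$, $\theta_{2k+1}$ and all $\theta_{2i}$. Each map $\theta_{2i-1}\mapsto w_i$ then has an inverse with Lipschitz constant $\la1$. So the remaining integral is taken against a product of measures in $w_1,\dots,w_k$. Including the weight $|w_i|$, each of these measures lives where $|w_i|\approx1$ and gives mass $\la|I|^\eps$ to intervals of length $|I|\ga R^{-1}$.

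Split each measure into dyadic pieces, rescale the pieces to $[1,2]$, and divide by a factor $\approx1$. The resulting frequency $\tau$ satisfies $|\tau|\approx R|\omega(\bq,\bq')|\la R$, so Theorem \ref{thm:bourgain} applies when $|\tau|\ge1$. For each fixed $\gamma>0$, it shows that the pairs with $|\omega(\bq,\bq')|\ge\delta^{-\gamma}R^{-1}$ contribute $\la\delta^{\gamma\gamma_1}$ to \eqref{eq:chain}.

Let $\gamma\to0$ slowly, and undo the convolution from Step 2. We obtain a substantial set of tuples $(\theta,u,u_1,\theta',u',u_1')$, with $u,u_1\in U_\theta$ and $u',u_1'\in U_{\theta'}$, on which $|\omega|\la R^{-1}$. We may assume that $|u-u_1|\approx|u'-u_1'|\approx1$. Dividing by these differences gives
\begin{equation}\label{eq:slopes}
\Big|\frac{c(\theta,u)-c(\theta,u_1)}{u-u_1}+\frac{c(\theta',u')-c(\theta',u_1')}{u'-u_1'}\Big|\la R^{-1}.
\end{equation}

\textsc{Step 4.} We remove the dependence on $u$. By Fubini's theorem, we can fix the primed variables in \eqref{eq:slopes}, and one $u_1$ for each $\theta$. This gives a number $\tau_0$, a function $e(\theta)$ and a substantial set $U'\subset U$ on which
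\[
|c(\theta,u)-\tau_0u-e(\theta)|\la R^{-1}.
\]
Apply Steps 1--3 to $U'$. Both quotients in \eqref{eq:slopes} are now within $\la R^{-1}$ of $\tau_0$, so $|\tau_0|\la R^{-1}$. Thus $|c(\theta,u)-e(\theta)|\la R^{-1}$ on $U'$.

\textsc{Step 5.} We show that $e$ is affine on a substantial set. By pigeonholing and adjusting $e$, we can make $R|c-e|$ smaller than any given quantity $\approx1$ on a substantial subset of $U'$. By Bernstein's inequality, \eqref{eq:parallel} then holds there with $e(\theta)$ in place of $c$. Keep only those $\theta$ over which this subset has a substantial section, and call their set $\Theta$.

Apply Step 1 once more. Extend the $u$-integral in \eqref{eq:single} to $\R$ and use Plancherel's theorem in $u$. This gives $\eta\in\R$ and a unit vector $g\in L^2([0,1])$ with
\[
\int_\Theta\big|\widehat g\big(-\eta\theta-\zeta e(\theta)\big)\big|^2\,d\rho(\theta)\ga1.
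\]
Since $g$ is supported in $[0,1]$, we have $\sum_{n\in\mathbb Z}\sup_{[n,n+1]}|\widehat g|^2\lesssim1$. So $\eta\theta+\zeta e(\theta)$ lies in a single unit interval for a substantial set of $\theta\in\Theta$. On that set, $e(\theta)=\alpha+\beta\theta+O(R^{-1})$ for some $\alpha,\beta$. The set contains two points at distance $\approx1$, and $|e|\la1$, so $|\alpha|,|\beta|\la1$. \qed

\begin{thebibliography}{99}

\bibitem{ARW} A.~Algom, F.~Rodriguez Hertz and Z.~Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{Bo} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem{BD} J.~Bourgain and S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017), 744--771.

\bibitem{Bu} R.~E.~G.~Bushling, \emph{Strong exceptional parameters for the dimension of nonlinear slices}, arXiv preprint, October 2025.

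\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang and D.~Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{Co} A.~C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

\bibitem{FM} K.~Falconer and P.~Mattila, \emph{Strong Marstrand theorems and dimensions of sets formed by subsets of hyperplanes}, J. Fractal Geom. \textbf{3} (2016), 319--329.

\bibitem{G6} S.~Gan, S.~Guo, L.~Guth, T.~L.~J.~Harris, D.~Maldague and H.~Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.

\bibitem{GSW} L.~Guth, N.~Solomon and H.~Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{GWZ} L.~Guth, H.~Wang and J.~Zahl, \emph{A streamlined proof of the Kakeya set conjecture in $\R^3$}, arXiv:2601.14411.

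\bibitem{KLT} N.~H.~Katz, I.~\L aba and T.~Tao, \emph{An improved bound on the Minkowski dimension of Besicovitch sets in $\R^3$}, Ann. of Math. \textbf{152} (2000), 383--446.

\bibitem{KZ} N.~H.~Katz and J.~Zahl, \emph{An improved bound on the Hausdorff dimension of Besicovitch sets in $\R^3$}, J. Amer. Math. Soc. \textbf{32} (2019), 195--259.

\bibitem{Ke} T.~Keleti, \emph{Small union with large set of centers}, in: Recent Developments in Fractals and Related Fields, Birkh\"auser, 2017.

\bibitem{Ma1} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Ma2} P.~Mattila, \emph{A survey on the Hausdorff dimension of intersections}, arXiv:2301.13478.

\bibitem{Ob} D.~M.~Oberlin, \emph{Exceptional sets of projections, unions of $k$-planes and associated transforms}, Israel J. Math. \textbf{202} (2014), 331--342.

\bibitem{OAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint, September 2026, github.com/openai/math.

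\bibitem{Or} T.~Orponen, \emph{Slicing sets and measures, and the dimension of exceptional parameters}, J. Geom. Anal. \textbf{24} (2014), 47--80.

\bibitem{PST} T.~Pham, C.-Y.~Shen and D.~T.~Tran, \emph{On Mattila's intersection problem in the plane: sharp dimension and positive measure of rotated difference sets}, arXiv:2610.16114.

\bibitem{WZs} H.~Wang and J.~Zahl, \emph{Sticky Kakeya sets and the sticky Kakeya conjecture}, arXiv:2210.09581.

\bibitem{WZ} H.~Wang and J.~Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\end{thebibliography}

\end{document}
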